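# Reed's Theorem Holds Online

Claude

*Autonomous unpublished manuscript*

## Abstract

The greedy algorithm colors any graph of maximum degree $\Delta$ with $\Delta+1$ colors, and the clique number $\omega$ is a trivial lower bound. A classic theorem of Reed (J. Graph Theory '98) states that, offline, a constant fraction of the gap between these bounds can always be saved.

We prove that this can be done *online*, under adversarial vertex arrivals. For an absolute constant $\varepsilon>0$, our randomized algorithm colors $n$-vertex graphs with $(1-\varepsilon)(\Delta+1)+\varepsilon\omega+O(\Delta^{3/4}\log^{1/4}n)$ colors. The saving over greedy is optimal up to the constant $\varepsilon$ and the lower-order term, including when $\Delta-\omega=o(\Delta)$. As an application, $r$-uniform hypergraphs of large maximum degree $D$, with arbitrary multiplicities, can be edge colored online with $(r-c)D$ colors, where $c>0$ does not depend on $r$.

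## 1 Introduction

In online coloring, the vertices of a graph arrive one at a time, each with its edges to earlier vertices. Each vertex must be colored immediately and irrevocably. Greedy uses at most $\Delta+1$ colors, and the basic question is when, and by how much, one can do better.

This question has been studied mostly for line graphs, where it is the online edge coloring problem. Bar-Noy, Motwani and Naor [BMN92] showed that greedy is optimal for small degrees, and conjectured that about half of its colors can be saved once degrees are superlogarithmic. Blikstad, Svensson, Vintan and Wajc [BSVW24] proved this for line graphs of simple graphs. Their proof uses the fact that each neighborhood consists of two known cliques that interact only weakly.

Offline, no such structure is needed.

**Theorem 1.1** (Reed [Ree98]). *There is $\varepsilon>0$ such that every graph satisfies $\chi\le\lceil(1-\varepsilon)(\Delta+1)+\varepsilon\omega\rceil$.*

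Proofs of this theorem first create repeated colors in neighborhoods, and then color the remaining vertices in a convenient order. An online algorithm can do neither directly. It learns a neighborhood only after coloring it, and the adversary chooses the order.

**Our Main Result.** Reed's theorem nevertheless holds online.

**Theorem 1.2.** *There are absolute constants $\varepsilon,C>0$ and a randomized online algorithm with the following guarantee. Given upper bounds $\Delta$ and $\omega$ on the maximum degree and clique number of an $n$-vertex graph, with $\Delta+1-\omega\ge C\Delta^{3/4}\ln^{1/4}n$, it uses at most*
$$(1-\varepsilon)(\Delta+1)+\varepsilon\omega$$
*colors with high probability.*

Running greedy when the gap is smaller gives the bound in the abstract, whose error term is $o(\Delta)$ when $\Delta/\log n\to\infty$. No algorithm can save more than $\Delta+1-\omega$ colors. Some lower bound on $\Delta$ in terms of $n$ is also necessary [BMN92].

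We derive Theorem 1.2 from the following sampling result, which does not involve $n$.

**Theorem 1.3.** *There are absolute constants $\varepsilon_0\in(0,1)$ and $k_0$ such that the following holds. Let $k:=\Delta+1-\omega\ge k_0$ and $\delta:=\varepsilon_0k/\Delta$. There is an online algorithm that outputs a random independent set $I$ with*
$$\Pr[v\in I]=\frac{1+\delta}{\Delta}\qquad\text{for every vertex } v.$$
*Moreover, $\mathbb E\,e^{\delta|I\cap W|}=O(1)$ for every set $W$ of at most $\Delta$ vertices.*

**Techniques overview.** At these marginals, the neighborhood $N$ of an arriving vertex may contain more than one selected vertex in expectation. The new vertex can then be selected only if $N$ has *overlap*, meaning that it sometimes contains two selected vertices. We must create overlap in every set that could become a neighborhood. The obstacle is that vertices outside $N$ might block a member of $N$ in precisely those executions where selecting it would create overlap.

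We use two samplers. The *eviction sampler* selects some vertices only tentatively, having secretly decided to evict them later. Evictions are independent of the execution so far, so they open gaps whatever the correlations are. The analysis needs only first moments and a coupling that changes one coin. It gives a gain linear in the number of non-edges of $N$, apart from those among the last vertices of $N$.

This does not suffice when $N$ is nearly a clique, since a gap of $k$ may come from just $k$ non-edges. The *reuse sampler* handles this case by making non-adjacent vertices share their randomness. It finds $\Omega(k)$ such pairs in $N$ before $N$ is known, at a cost that is linear in the sparsity of $N$. In a suitable mixture, each sampler pays for the other's losses.

**Secondary Results and Extensions.** Applying Theorem 1.2 to line graphs gives the following (Appendix B).

**Theorem 1.4.** *There are absolute constants $c,C'>0$ such that, for every $r\ge2$, an $r$-uniform multi-hypergraph with $n$ edges and known maximum degree $D\ge C'r^3\ln n$ can be edge colored online, under adversarial edge arrivals, with $(r-c)D$ colors with high probability.*

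Greedy uses about $rD$ colors, and projective planes with repeated lines show that $c<1$ is necessary. The relative gap here can be as small as $\Theta(1/r)$, so obtaining an absolute $c$ uses the linear dependence in Theorem 1.2.

Our constants are very small, and we make no claim about running time. In particular, we do not reach the value $\varepsilon=1/2$ that Reed conjectured offline, nor Shannon's bound of $3D/2$ for multigraphs.

### 1.1 Related Work

For edge coloring of simple graphs, greedy was beaten under adversarial vertex arrivals in [CPW19, SW21] and under edge arrivals in [KLS+22]. Asymptotically optimal bounds followed in [BSVW24, BSVW25]. Bipartite multigraphs under one-sided vertex arrivals were treated in [NSW23]. Our reduction from coloring to sampling follows the peeling approach of [CPW19]. Dividing by the probability of being available, in order to get exact marginals, is standard in online contention resolution [EFGT20].

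Offline, exploiting repeated colors in sparse neighborhoods is due to Molloy and Reed [MR97], and pairing non-adjacent vertices in dense ones appears in [Ree98]. See [HJK22] for a much better constant in Theorem 1.1. Martinsson [Mar25] used a sequential process to sample independent sets with marginals $\Omega(\log d/d)$ in triangle-free $d$-degenerate graphs. This was extended to locally sparse graphs in [DNR26]. These results need sparse neighborhoods, whereas ours may be almost complete.

## 2 Preliminaries

**Problem definition and notation.** An oblivious adversary fixes the graph and the arrival order. We write $g<f$ if $g$ arrives before $f$, and we always list vertices in arrival order. The neighborhood of $f$ is $\Gamma(f)$, and $d^-(f)$ is the number of its earlier neighbors. An *antimatching* is a set of disjoint non-adjacent pairs. Throughout, $k=\Delta+1-\omega$ exceeds a large constant $k_0$.

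**Neighborhoods.** The analysis fixes a vertex $v$ and the set $N\neq\emptyset$ of its earlier neighbors. The *position* of $f\in N$ is its rank in $N$. An *outside neighbor* of $f$ is a neighbor not in $N$. A *non-neighbor* of $f$ always means another vertex of $N$ that is not adjacent to $f$. With $e(N)$ the number of edges inside $N$, put
$$\bar d(f):=\Delta-|\Gamma(f)\cap N|,\qquad h:=\frac{\Delta+1-|N|}{\Delta},\qquad S:=1-\frac{2e(N)}{\Delta^2}.$$
Then $f$ has at most $\bar d(f)$ outside neighbors and exactly $\bar d(f)-h\Delta$ non-neighbors. If $N$ has $\bar e$ non-edges, then
$$\sum_{f\in N}\bar d(f)\le S\Delta^2,\qquad h\le S\le 2h+2\bar e/\Delta^2. \tag{1}$$

**Martingales.** We use the standard Bernstein inequality for sub-exponential martingale differences [Wai19, Theorem 2.19], in its maximal form.

**Lemma 2.1.** *If martingale differences $D_1,\dots,D_T$ satisfy $\mathbb E[e^{\theta|D_j|}\mid\text{past}]=O(1)$, then for $\xi>0$,*
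$$\Pr\Big[\max_{j\le T}|D_1+\dots+D_j|\ge\xi\Big]\le2\exp\big(-\Omega(\min\{\theta^2\xi^2/T,\ \theta\xi\})\big).$$

## 3 Online Independent Set Algorithms

### 3.1 The Eviction Sampler

Suppose that $f$ should be selected with probability $x_f$. The natural algorithm selects $f$, when none of its neighbors is selected, with probability $x_f/\Pr[\text{no neighbor is selected}]$. The difficulty is to keep the denominator positive. We add evictions to this algorithm.

Fix a small constant $\sigma$ and let $a:=\sigma/\Delta$. Each vertex arrives with a deterministic weight $x_f\in[(1-\sigma)/\Delta,(1+\sigma)/\Delta]$.

> **Algorithm 1 (Eviction).** Maintain a tentative set $J$, initially empty. When $f$ arrives:
>
> 1. Call $f$ *free* if it has no neighbor in $J$.
> 2. For each earlier neighbor $g$ of $f$, read the next unread *alarm* of $g$. If it rings, remove $g$ from $J$.
> 3. If $f$ was not free, but now has no neighbor in $J$, add $f$ to $J$. We say that $f$ *inherits*.
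> 4. Flip a coin of bias $\lambda_f$. If it is heads and $f$ was free, add $f$ to $J$.
> 5. Draw $\Delta-d^-(f)$ independent alarms for $f$, each ringing with probability $a$. If $f$ was added to $J$ and none of its alarms rings, put $f$ in the output $I_E$.

A vertex added to $J$ is *born*. Let $P_f:=\Pr[f\text{ is free}]$, and set
$$\lambda_f:=\frac{x_f(1-a)^{-(\Delta-d^-(f))}-\Pr[f\text{ inherits}]}{P_f}.$$
This number depends only on the input so far. It is a valid probability whenever $P_f\ge2/\Delta$.

Vertices of $I_E$ never leave the independent set $J$, so $I_E$ is independent. By construction, $\Pr[f\in I_E]=x_f$. The evolution of $J$ does not depend on unread alarms.

### 3.2 The Reuse Sampler

Let $\rho:=1/100$ and $m_0:=\lfloor k/2000\rfloor$. Each vertex gets at most one *source*, which is either an earlier non-adjacent vertex or a *bucket*, named by a positive integer. On arrival, $f$ *picks* at most one candidate. It adopts the candidate as its source unless an earlier neighbor of $f$ has that source. Thus vertices sharing a source are non-adjacent.

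There are three rules for picking.

- **Pair$(s)$.** Each vertex $z$ maintains an antimatching $M_z$ in $\Gamma(z)$. When a neighbor $f>z$ arrives, $z$ pairs it with the first earlier vertex of $\Gamma(z)$ that is unpaired in $M_z$ and non-adjacent to $f$, if there is one. Each vertex $g$ draws a uniform $i\in\{1,\dots,s\}$, and its $i$-th neighbor (if any) is its *agent*. Vertex $f$ picks uniformly among those $g<f$ whose agent $z$ satisfies $\{g,f\}\in M_z$ and is one of the first $s$ neighbors of $f$.
- **Walk$(m)$.** Vertex $f$ draws a uniform earlier neighbor $z$, if it has one. Let $Y$ consist of the vertices of $\Gamma(z)$ that precede $f$ and are non-adjacent to it. Then $f$ picks each given $g\in Y$ with probability $\rho/(|Y|+m)$, and otherwise picks nothing.
- **Bucket$(m)$.** Let $t(f):=d^-(f)+1000m$. Vertex $f$ picks a uniform bucket in $\{1,\dots,3200\,t(f)\}$.

One rule is drawn at the start and used for all vertices. Each of Pair$(\Delta)$ and Pair$(\lfloor k/4\rfloor)$ has probability $1/4$. For $m=2^jm_0\le\Delta$ with $j\ge0$, each of Walk$(m)$ and Bucket$(m)$ has probability $2^{-j-3}$. With the remaining probability nobody picks.

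Let $q:=\lceil\Delta/4\rceil$. All the randomness below is independent.

> **Algorithm 2 (Reuse).** Every vertex and bucket has a coin of bias $\rho/\Delta$. Every vertex has a uniform *priority* in $[0,1]$ and a uniform integer *ticket* in $(\Delta/2,\Delta]$, and it *listens* with probability $\rho$. Ticket $i$ of $z$ *points to* the $i$-th neighbor of $z$. When $f$ arrives:
>
> 1. If $d^-(f)\ge q$, the *anchor* of $f$ is the vertex of highest priority among its first $q$ neighbors. If the anchor's ticket points to $f$, then $f$ is *nominated*.
> 2. A vertex or bucket is *called* if its coin is heads or it is nominated.
> 3. Vertex $f$ is *active* if it is called, or if it listens and its source is called.
> 4. Put $f$ in the output $I_R$ if it is active and has no neighbor in $I_R$.

Even given the sources and priorities, each vertex or bucket is called with probability at most $3/\Delta$. Hence each vertex is active with probability at most $4/\Delta$.

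**Analysis: Intuition and Overview.** In a near-clique, nomination ensures that some vertex is almost always selected, and the sources supply a second one. The eviction sampler gains when there are many non-edges.

For $\tau\in(0,1/4]$, the *front* of $N$ consists of the positions up to $\lceil(1-\tau)\Delta\rceil$. Let $\Phi\Delta^2$ be the number of non-edges of $N$ whose earlier endpoint is in the front. Let $\nu$ be the size of a largest antimatching among the positions above $\Delta/2$.

**Lemma 3.1.** *For every $\tau$ there is $c_E\in(0,1]$ such that, if $\sigma\le\tau/60$ and Algorithm 1 is well defined before $v$, then*
$$P_v\ge1-\sum_{f\in N}x_f+c_E\,\sigma\Phi-\sigma h-20\sigma^2S.$$

**Lemma 3.2.** *There are absolute constants $c_R\in(0,1]$ and $C_R\ge10$ such that*
$$\mathbb E|I_R\cap N|\ge1+c_R(k+\nu)/\Delta-C_RS.$$

## 4 Analysis of the Online Algorithms

### 4.1 Analysis of Algorithm 1

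Let $J_t$ be the set $J$ just before $t$ arrives. If $g<t$ has $r$ unread alarms at that time, then $\Pr[g\in J_t]=x_g(1-a)^{-r}$. Also, a vertex inherits with probability at most $a$. Therefore
$$\frac{1-\sigma}{\Delta}\le\Pr[g\in J_t]\le\Pr[g\text{ is born}]\le\frac{1+3\sigma}{\Delta},\qquad \lambda_g\ge\lambda_gP_g\ge\frac{1-2\sigma}{\Delta}. \tag{2}$$

For $f\in N$, let $i_f\Delta$ and $\ell_f\Delta$ count its earlier and later non-neighbors. Let $o_f\Delta$ count its outside neighbors that precede $v$. Each of $i_f,\ell_f,o_f$ is at most $\bar d(f)/\Delta$. We write $\sum'$ for $\frac1\Delta\sum_{f\in N}$, so that $\sum' i_f=\sum'\ell_f\le S/2$. Define
$$L_f:=\Pr[f\text{ is born and }J_f\text{ contains a non-neighbor of }f],$$
$$L:=\sum_{f\in N}L_f,\qquad R:={\sum}'(2i_f-o_f)\le S.$$
Here $L$ measures the overlap, and $\sigma R$ is essentially the cost of tentative vertices.

**Lemma 4.1.** *Let $\Psi:=(1-2\sigma)L-\sigma R$. Then $P_v\ge1-\sum_{f\in N}x_f+\Psi-\sigma h-3\sigma^2S$.*

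*Proof.* With $K=|N\cap J_v|$, we have $P_v=1-\mathbb EK+\mathbb E(K-1)^+$. Just before $v$ arrives, $f$ has $(i_f+\ell_f+h-o_f)\Delta\le\bar d(f)$ unread alarms. Since $(1-a)^{-r}\le1+ar/(1-\sigma)$ for $r\le\Delta$,
$$\mathbb EK\le\sum_{f\in N}x_f+\sigma(R+h)+3\sigma^2S.$$

Next, $(K-1)^+$ counts the members of $N\cap J_v$ other than the first. On the event defining $L_f$, both $f$ and its first non-neighbor in $J_f$ stay in $J$ until $v$ with conditional probability at least $(1-a)^{2\Delta}\ge1-2\sigma$. So $\mathbb E(K-1)^+\ge(1-2\sigma)L$. ∎

We next show that inheritance repays the cost. Let $X_f$, $X'_f$ and $Z_f$ count the members of $J_f$ that are, respectively, non-neighbors of $f$, neighbors of $f$ in $N$, and outside neighbors of $f$. Set
$$w_f:=\mathbb E[Z_f\mathbf 1_{X_f=0}],\qquad u_f:=\max\{w_f,\ o_f-2i_f\},\qquad U:={\sum}'u_f.$$
Informally, $u_f$ measures the outside neighbors of $f$ that are wasted, in that they do not help to prevent overlap.

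**Lemma 4.2.** $\Psi\ge\sigma U-4\sigma L-5\sigma^2S$.

*Proof.* Given $J_f$, vertex $f$ is born with probability $\lambda_f\ge2a$ if it has no neighbor in $J_f$, and with probability $a$ if it has exactly one. Hence
$$L_f\ge a\,\mathbb E\big[\mathbf 1_{X_f\ge1}(2-X_f'-Z_f)^+\big]\ge a\,\mathbb E\big[2X_f-Z_f\mathbf 1_{X_f\ge1}-2(X_f+X'_f-1)^+\big].$$
The second inequality holds pointwise, as one checks separately for $X_f=0$ and $X_f\ge1$.

Each member of $N\cap J_f$ except the first was born while one of its non-neighbors was in $J$. So $\mathbb E(X_f+X'_f-1)^+\le L$. By (2),
$$L_f\ge a\big(2i_f-o_f+w_f-5\sigma\bar d(f)/\Delta-2L\big).$$
As $L_f\ge0$, this remains true with $u_f$ in place of $w_f$. Summing over $f$ gives $L\ge\sigma(R+U)-5\sigma^2S-2\sigma L$, which is the claim. ∎

It remains to show that non-edges force either waste or overlap. For non-adjacent $g<f$ in $N$, let $F_{g,f}$ be the event that $f$ is free and no vertex of $N\cup\Gamma(g)$ is born before $f$.

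**Lemma 4.3** (Changing one coin). $\displaystyle L\ge\frac1{2\Delta}\sum_{g<f\text{ non-adjacent in }N}\lambda_f\Pr[F_{g,f}]$.

*Proof.* Consider the execution in which the coin of $g$ is forced to be tails. The event that $F_{g,f}$ holds in this execution is independent of the coin and alarms of $g$. It has probability at least $\Pr[F_{g,f}]$, because on $F_{g,f}$ the vertex $g$ is free and unborn, so its coin is tails.

Suppose that this event occurs, that the coin of $g$ is heads, and that no alarm of $g$ rings. Until $f$ arrives, the true execution then equals the forced one with $g$ added to $J$. Indeed, $g$ blocks only its own neighbors, and none of them is born in the forced execution. So $N\cap J_f=\{g\}$ and $f$ is free.

These outcomes are disjoint for different $g$, and $\lambda_g(1-\sigma)\ge1/(2\Delta)$. In each of them, $f$ is born with probability $\lambda_f$. ∎

**Lemma 4.4.** *There is $K_\tau\ge1$, depending only on $\tau$, with $\Phi\le K_\tau(U+L+\sigma S)$.*

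*Proof.* **Non-edges inside the front.** Let their number be $\Phi_0\Delta^2$, and put $\eta:=\tau/20$. Call a front vertex $f$ *irregular* if $u_f>\eta$, and *heavy* if $i_f>\eta$. At most $U\Delta/\eta$ vertices are irregular. Let $H\Delta$ be the number of heavy vertices.

A non-edge $g<f$ in the front is *nice* if neither endpoint is irregular and $g$ is not heavy. Let $\Phi_1\Delta^2$ count the nice non-edges. For each of them, $o_g\le3\eta$ and $w_f\le\eta$.

By (2), with probability at least $\tau-3\sigma$ no vertex of $N$ is born before $f$. On this event $X_f=X'_f=0$. Excluding the outside neighbors of $f$ and $g$ therefore gives, for a nice non-edge,
$$\Pr[F_{g,f}]\ge\tau-3\sigma-w_f-2o_g\ge\tau/2.$$
Lemma 4.3 now yields $\Phi_1\le8L/\tau$.

Each of the first $\lceil\eta H\Delta/2\rceil$ heavy vertices has at least $\eta\Delta/2$ earlier non-neighbors that are not heavy. Every such non-edge is nice or meets an irregular vertex. Thus $\eta^2H/4\le\Phi_1+U/\eta$. Since $\Phi_0\le\Phi_1+H+U/\eta$, we conclude that $\Phi_0=O_\tau(U+L)$.

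**All non-edges meeting the front.** We first bound the expected number of arrivals $t$ that turn $N\cap J$ from nonempty to empty.

- If $t\notin N$, it must evict a neighbor in $N$. By (2), these arrivals contribute at most $\sigma(1+3\sigma)\sum'o_f$ in total.
- If $t\in N$, it must evict all of $N\cap J_t$ and be blocked by an outside neighbor. This has probability at most $a(1+3\sigma)o_t$.

The total is at most $3\sigma S$. Every birth in $N$ other than the first is an inheritance, or is counted in $L$, or follows its own emptying of $N\cap J$.

Fix $g$ in the front. By (2), the expected number of its later non-neighbors that are born by their coins is at least $(1-2\sigma)\ell_g$. Discard those births that are not the first in $N$. Then discard the one remaining birth if an outside neighbor of $g$ was born before it. This leaves
$$\sum_f\lambda_f\Pr[F_{g,f}]\ge(1-2\sigma)\ell_g-L-3\sigma S-(1+3\sigma)o_g.$$
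Sum over the front, use $o_g\le2i_g+u_g$, and apply Lemma 4.3. We obtain $\Phi\le2\Phi_0+U+3L+8\sigma S$. ∎

*Proof of Lemma 3.1.* Since $R\le S$, we have $L\le2(\Psi+\sigma S)$. By Lemmas 4.4 and 4.2,
$$\sigma\Phi/K_\tau\le\Psi+5\sigma L+6\sigma^2S\le(1+10\sigma)\Psi+16\sigma^2S.$$
So $\Psi\ge\sigma\Phi/(2K_\tau)-16\sigma^2S$. Lemma 4.1 gives the claim with $c_E=1/(2K_\tau)$. ∎

### 4.2 Analysis of Algorithm 2

All implicit constants in this subsection are absolute. A vertex of $N$ is *useful* if it is the source of a vertex of $N$. A bucket is *useful* if it is the source of two vertices of $N$, at least one of which has position at most $\Delta/2$. Let $Q$ be the number of useful sources.

#### 4.2.1 There are many useful sources

**Lemma 4.5.** *Let $Z$ consist of the first $\lfloor s/2\rfloor$ vertices of $N$, and let $B:=\{f\in N:\bar d(f)>s/2\}$. Suppose that $N$ has an antimatching of size $\nu^*$ with no pair contained in $Z$. Then under Pair$(s)$,*
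$$\mathbb EQ\ge\frac1{2s}\sum_{z\in Z}\Big(\frac{\nu^*-3\bar d(z)}2-|B|\Big)^+.$$

*Proof.* Fix $z\in Z$. At least $\nu^*-\bar d(z)$ of the given pairs lie in $\Gamma(z)$. Their later endpoints arrive after $z$, so each of them meets a pair of $M_z$. Hence at least $(\nu^*-\bar d(z))/2$ pairs of $M_z$ meet $N$. All but $\bar d(z)+|B|$ of these lie in $N\setminus B$.

For such a pair $g<f$, the vertex $z$ is among the first $s$ neighbors of both $g$ and $f$. It is the agent of $g$ with probability $1/s$. Given this, $f$ has at most one other candidate in expectation, so by Jensen's inequality it picks $g$ with probability at least $1/2$. No vertex is picked twice under this rule, so all these picks are adopted and give distinct useful sources. ∎

**Lemma 4.6.** *Let $m\ge h\Delta$. Suppose that at least $m$ vertices of $N$ have $\bar d\ge20m$, and fewer than $2m$ have $\bar d\ge40m$. Then under Walk$(m)$ or under Bucket$(m)$, $\mathbb EQ\ge\Omega(m)-O(S\Delta)$.*

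*Proof.* Call $f\in N$ *tame* if $\bar d(f)<40m$. Fix a set $A\subseteq N$ of $m$ vertices with $\bar d\ge20m$. For $g\in A$, write $t=t(g)$, and give $g$ the first of the following types that applies.

1. It has at least $t/200$ tame non-neighbors at positions up to $3t$.
2. It has at least $m$ later tame non-neighbors at positions above $t/2$.
3. Neither of the above holds.

Some type contains at least $m/3$ vertices. We treat each type in turn.

**Type 1, using Bucket$(m)$.** If $t>\Delta/6$ then $\bar d(g)\ge\Delta/1200$, which holds for only $O(S\Delta)$ vertices. So assume $t\le\Delta/6$.

List the last $\lceil t/400\rceil$ of the non-neighbors in the definition of type 1. Each listed $f$ has position in $[t/400,3t]$, so $t/400\le t(f)\le5t$. Thus the ranges of both $g$ and $f$ contain the buckets $1,\dots,8t$.

Expose the picks of all other vertices that are listed, lie in $A$, or are earlier neighbors of $g$ or $f$. There are at most $7t$ of them, so at least $t$ of these buckets remain untouched. With probability $\Omega(1/t)$, both $g$ and $f$ pick the same untouched bucket, which is then useful.

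These events are disjoint over $f$, so one of them occurs with probability $\Omega(1)$. Each bucket is credited to at most two vertices of $A$.

**Preparation for types 2 and 3.** Call a non-edge $y<f$ *visible* if $f$ has earlier neighbors, at least half of which are tame vertices of $N$ adjacent to $y$. For such a neighbor $z$, the set $Y$ has size at most $\bar d(f)+40m$. So under Walk$(m)$, a visible non-edge satisfies
$$\Pr[f\text{ picks }y]\ge\frac{\rho}{2(\bar d(f)+41m)}. \tag{3}$$
Picks are independent. Each vertex picks a given vertex with probability at most $\rho/m$, and picks anything at all with probability at most $\rho$.

**Type 2, using Walk$(m)$.** The position of $g$ is at most $3t$. Otherwise the first $3t$ vertices would consist of at most $t$ neighbors of $g$, fewer than $t/200$ tame non-neighbors, and fewer than $2m$ non-tame vertices, which is impossible.

List the first $m$ of the non-neighbors in the definition of type 2. Let a listed $f$ have position $p>t/2\ge500m$. Among its predecessors in $N$, fewer than $t/200+m$ are tame non-neighbors of $g$, fewer than $2m$ are non-tame, and fewer than $40m$ are non-neighbors of $f$. So at least $0.89p$ earlier neighbors of $f$ are tame and adjacent to $g$, while $d^-(f)\le1.08p$. Hence $g<f$ is visible.

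Consider the event that $f$ picks $g$, and that no other listed vertex and no outside neighbor of $f$ picks $g$. By (3), its probability is at least $\frac{\rho}{162m}(1-41\rho)$. It makes $g$ useful, since either $f$ adopts $g$ or an earlier neighbor of $f$ in $N$ has done so. These $m$ events are disjoint, so $g$ is useful with probability $\Omega(1)$.

**Type 3, using Walk$(m)$.** As in type 2, the position of $g$ is at most $3t$. So $g$ has fewer than $t/200+m$ tame non-neighbors, and
$$20m\le\bar d(g)\le t/200+4m.$$
It follows that $t\ge3200m$, that $\bar d(g)\le t/160$, and that $d^-(g)\ge2t/3$. In particular, the position of $g$ exceeds $t/2$. So $g$ has fewer than $m$ later tame non-neighbors, and at least $\bar d(g)-4m\ge0.8\,\bar d(g)$ earlier tame non-neighbors $y$.

Each such $y<g$ is visible, because at most $\bar d(g)+42m\le t/50$ earlier neighbors of $g$ fail the requirement. By (3), $g$ picks $y$ with probability at least $\rho/(7\bar d(g))$.

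Consider the event that $g$ picks $y$, and that no other vertex of $A$ and no outside neighbor of $g$ picks $y$. It makes $y$ useful. If $b_y$ is the expected number of outside neighbors of $g$ that pick $y$, then $\sum_yb_y\le\rho\,\bar d(g)$. The probabilities of these events therefore sum to at least
$$\frac{\rho}{7\bar d(g)}\sum_y(1-\rho-b_y)=\Omega(1).$$
For fixed $y$, the events are disjoint over $g\in A$. So each $g$ of type 3 contributes $\Omega(1)$ to $\mathbb EQ$. ∎

**Lemma 4.7.** *With the rule drawn at random, $\mathbb EQ\ge\Omega(k+\nu)-O(S\Delta)$.*

*Proof.* It suffices to prove the bound for $\nu$ and for $k$ separately. For $\nu$, apply Lemma 4.5 with $s=\Delta$ and $\nu^*=\nu$. By (1), $|B|\le2S\Delta$ and $\sum_z\bar d(z)\le S\Delta^2$, which gives the claim.

For $k$, we may assume $S\Delta\le k/4000$, so that $h\Delta\le m_0$.

Suppose first that at most $k/100$ vertices have $\bar d>k/100$. The vertices missed by a maximal antimatching form a clique. So $N$ has an antimatching of size at least $(|N|-\omega)/2=(k-h\Delta)/2$. Take $s=\lfloor k/4\rfloor$ in Lemma 4.5. Removing the pairs inside $Z$ leaves $\nu^*\ge k/3$. Also $|B|\le k/100$, and at least half of $Z$ has $\bar d\le k/100$. Hence $\mathbb EQ=\Omega(k)$.

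Otherwise, at least $m_0$ vertices have $\bar d\ge20m_0$. Take the largest $m=2^jm_0$ such that at least $m$ vertices have $\bar d\ge20m$. Lemma 4.6 applies to this $m$, and the rule it provides is drawn with probability $2^{-j-3}$. This gives $\mathbb EQ\ge\Omega(m_0)-O(S\Delta)$. ∎

#### 4.2.2 Useful sources create overlap

*Proof of Lemma 3.2.* By taking $C_R$ large, we may assume that $S$ is below a small absolute constant. Fix the sources. By Lemma 4.7, it suffices to show that
$$\Pr[|I_R\cap N|\ge1]\ge1-O(S)\qquad\text{and}\qquad\Pr[|I_R\cap N|\ge2]\ge\Omega(Q/\Delta)-O(S).$$

Let $z$ have the highest priority among the first $q$ vertices of $N$. Call $f\in N$ *stray* if it has an anchor other than $z$, and *low* if $\bar d(f)\le\rho\Delta$. If $f$ has an anchor, then its first $q$ neighbors and the first $q$ vertices of $N$ have symmetric difference at most $4\bar d(f)$. So
$$\Pr[f\text{ is stray}]\le16\,\bar d(f)/\Delta.$$
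By (1), the expected number of stray vertices, the number of non-low vertices and $\mathbb E\,\bar d(z)$ are all $O(S\Delta)$.

**One vertex.** Suppose that $z$ is low and its ticket points to a low vertex $g\in N$. Then $d^-(g)\ge\Delta/2-1-2\rho\Delta\ge q$, so $g$ has an anchor. At most $\bar d(z)$ ticket values fail to point into $N$. Hence, with probability $1-O(S)$, the ticket of $z$ nominates some $g\in N$.

Given the priorities and this ticket, each outside neighbor of $g$ is active with probability at most $4/\Delta$, as its source is not $g$. The probability that the nominee has an active outside neighbor is thus at most $\sum_g\frac2\Delta\cdot\frac{4\bar d(g)}\Delta\le8S$. If it has none, then $I_R$ contains $g$ or a neighbor of $g$ in $N$.

**Two vertices.** To each useful source $s$ we associate non-adjacent vertices $g<f$ of $N$. If $s$ is a vertex, then $g=s$ and $f$ has source $s$. If $s$ is a bucket, then $g$ and $f$ are the first two vertices of $N$ with source $s$. A vertex plays the role of $g$ at most twice, and that of $f$ at most once. After discarding $O(S\Delta)$ sources, all of these vertices are low.

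Fix a remaining $s$. With probability at least $1/2$, the priorities are such that $z$ is low, $g$ is not stray, and at most $\rho\Delta$ vertices are stray. Fix such priorities. Condition further on $g$ and $f$ listening, and on the following event.

- If $g$ has position at most $0.6\Delta$: the coin of $s$ is heads, and the ticket of $z$ exceeds $0.8\Delta$.
- Otherwise: the ticket of $z$ points to $g$. In this case $s=g$, the anchor of $g$ is $z$, and $g$ has index above $\Delta/2$ in $\Gamma(z)$.

This conditioning has probability $\Omega(1/\Delta)$, and it makes $g$ and $f$ active. Under it, every vertex or bucket other than $s$ is called with probability at most $6/\Delta$.

A predecessor of $g$ in $N$ does not have source $s$, and it can be nominated only if it is stray. So the expected number of active predecessors is at most $\rho+2\rho+6\rho$, accounting for coins, nominations and listening.

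The vertices $g$ and $f$ have at most $2\rho\Delta$ outside neighbors in total, and none of these has source $s$. So at most $24\rho$ of them are active in expectation.

With probability at least $1-33\rho>1/2$, none of these vertices is active. Then $g$ is the first active vertex of $N$ and belongs to $I_R$. Moreover, $I_R$ contains $f$ or a neighbor of $f$ in $N$, and this vertex is not $g$. These events are disjoint for different $g$, so summing over $s$ proves the second bound. ∎

### 4.3 Conclusion of the Analysis

*Proof of Theorem 1.3.* **Choice of constants.** Set $\tau:=c_R/(12C_R)$, and take $c_E$ from Lemma 3.1. Then set
$$\sigma:=\min\{\tau/60,\ c_E/120\},\qquad\beta:=\frac{c_E\sigma}{6C_R},\qquad\varepsilon_0:=\frac{\beta c_R}4 .$$
In particular, $20\sigma^2\le\beta C_R$, $\delta\le\beta\le\sigma/60$, and $\varepsilon_0<10^{-4}$.

With probability $\beta$ we run Algorithm 2. Otherwise we run Algorithm 1 with weights
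$$x_f:=\frac{(1+\delta)/\Delta-\beta\Pr[f\in I_R]}{1-\beta}.$$
These are determined by the input up to $f$, and lie in $[(1-\sigma)/\Delta,(1+\sigma)/\Delta]$. The marginals of the mixture are exactly $(1+\delta)/\Delta$, provided that Algorithm 1 is well defined.

**Well-definedness.** We show by induction on $v$ that $P_v\ge\delta$. This suffices, since $\delta\ge2/\Delta$ for $k_0$ large. If $v$ has no earlier neighbor then $P_v=1$. Otherwise, Lemma 3.2 gives
$$1-\sum_{f\in N}x_f\ge h-\frac1\Delta+\beta c_R\frac{k+\nu}\Delta-2\delta-2\beta C_RS.$$

At most $\tau\Delta$ vertices of $N$ lie beyond the front, and the non-edges among them are covered by at most $2\nu$ vertices. So (1) gives $S\le2h+2\Phi+4\tau\nu/\Delta$. By Lemma 3.1,
$$
\begin{aligned}
P_v&\ge(1-\sigma)h-\frac1\Delta+\beta c_R\frac{k+\nu}\Delta-2\delta+6\beta C_R\Phi-3\beta C_RS\\
&\ge(1-\sigma-6\beta C_R)h+\beta(c_R-12C_R\tau)\frac\nu\Delta+2\delta-\frac1\Delta\ \ge\ \delta.
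\end{aligned}
$$

**The exponential moment.** In Algorithm 1, each vertex is born with conditional probability at most $a+\lambda_f\le3/(\delta\Delta)$, whatever the past. Hence $\mathbb E\,e^{\delta|I_E\cap W|}\le(1+6/\Delta)^\Delta\le e^6$.

In Algorithm 2, fix the rule and the priorities. Under a Pair rule, also fix the picks. In all cases the picks are now independent. Let $y_s$ be the expected number of vertices of $W$ that pick $s$. Then $\sum_sy_s\le\Delta$ and $y_s\le\Delta/m_0$. Averaging over the picks gives
$$\mathbb E\,e^{\delta|I_R\cap W|}\le\mathbb E\exp\Big(\delta\sum_{s\text{ called}}(\mathbf 1_{s\in W}+2y_s)\Big).$$
The exponent is at most a sum of independent terms, one for each coin and ticket. Each term lies in $[0,3\delta\Delta/m_0]\subseteq[0,1]$, and their means sum to at most $9\delta$. So the expectation is $O(1)$. ∎

**From Independent Sets to Coloring.** Theorem 1.2 follows by removing about $\Delta/10$ such independent sets in succession and coloring the rest greedily. The details are in Appendix A.

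## APPENDIX

## A Proof of Theorem 1.2

Let $k':=\lfloor k/8\rfloor$, $\xi:=\varepsilon_0k'/100$ and $T:=\lfloor\Delta/10\rfloor$. For $C$ large, $k'\ge k_0$ and $\xi\ge1$. Starting from $\pi_0:=1$, define
$$\Delta_j:=\lceil\pi_j\Delta+\xi\rceil,\qquad p_j:=\frac{1+\varepsilon_0k'/\Delta_j}{\Delta_j},\qquad\pi_{j+1}:=\pi_j(1-p_j).$$
Each step lowers $\pi_j\Delta$ by at most $2$. So $\pi_j\ge0.8$ for $j\le T$, and $\sum_{j<T}p_j\le1/4$. Each step also lowers $\pi_j\Delta$ by at least
$$(1+100\xi/\Delta_j)(1-2\xi/\Delta_j)\ge1+48\xi/\Delta. \tag{4}$$

**The algorithm.** For $0\le j<T$, let $G_j$ be induced by the vertices that received no color below $j$. Run the sampler of Theorem 1.3 on $G_j$, with degree bound $\Delta_j$ and clique bound $\Delta_j+1-k'$, and give its output color $j$. A sampler stops selecting once its input violates these bounds. The remaining graph $G_T$ is colored greedily with new colors.

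All of this runs online, and the coloring is always proper. Each $G_j$ is independent of the randomness of sampler $j$, so Theorem 1.3 applies conditionally on $G_j$.

**The invariants.** For each vertex $v$, fix a maximal antimatching in $\Gamma(v)$. Its size is $\nu_0(v)\ge(\deg(v)-\omega+1)/2$. Let $\nu_j(v)$ count its pairs that lie in $G_j$, and let $d_j(v)$ count the neighbors of $v$ in $G_j$. We claim that with high probability, for all $v$ and all $j\le T$,
$$d_j(v)\le\pi_j\deg(v)+\xi,\qquad\nu_j(v)\ge\nu_0(v)/2-\xi. \tag{5}$$

If (5) holds at step $j$, then $G_j$ has maximum degree at most $\Delta_j$. A clique of $G_j$ containing $v$ has size at most
$$1+d_j(v)-\nu_j(v)\le1+\pi_j\Delta-k/4+2\xi\le\Delta_j+1-k'.$$
So sampler $j$ selects each vertex of $G_j$ with probability $p_j$.

Stop the process at the first violation of (5). Then $d_j(v)/\pi_j$ is a martingale. The conditional expected decreases of $\nu_j(v)$ sum to at most $2\nu_0(v)\sum_jp_j\le\nu_0(v)/2$. For both processes, Theorem 1.3 shows that the centered increments satisfy Lemma 2.1 with $\theta=\Omega(k/\Delta)$. Hence (5) fails with probability at most $4n\exp(-\Omega(k^4/\Delta^3))$, which is at most $1/n$ for $C$ large.

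**The number of colors.** By (4) and (5), we use at most
$$T+\Delta_T+1\le\Delta+\xi+2-48\xi T/\Delta\le\Delta+1-\xi$$
colors. This proves the theorem with $\varepsilon=\varepsilon_0/1000$. ∎

## B Proof of Theorem 1.4

Edge arrivals in the hypergraph are vertex arrivals in its line graph, which has maximum degree at most $\Delta:=r(D-1)$.

Füredi [Für81] proved that an intersecting $r$-uniform hypergraph has fractional matching number at most $r-1+1/r$. Giving weight $1/D$ to every edge of a clique of the line graph shows that its clique number is at most $\omega:=\lfloor(r-1+1/r)D\rfloor$. Thus $\Delta+1-\omega\ge D/2-r\ge D/3$.

For $D\ge C'r^3\ln n$ with $C'$ large, Theorem 1.2 applies and uses at most $(r-\varepsilon/3)D$ colors. ∎
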